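\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate}
\usepackage[margin=1.0in]{geometry}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newcommand\R{\mathbb R}
\newcommand\PP{\mathbb P}
\newcommand\E{\mathbb E}
\newcommand\Sph{\mathbb S_N}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cF{\mathcal F}
\newcommand\cI{\mathcal I}
\newcommand\cP{\mathcal P}
\newcommand\cQ{\mathcal Q}
\newcommand\dd{\,\mathrm d}
\newcommand\eps{\varepsilon}
\newcommand{\kld}[2]{\mathbf d(#1\,\|\,#2)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
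\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Sampling from the Gibbs measure of spherical spin glasses:\\ the algorithmic free energy and the hardness threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The continuous random energy model is a toy version of the mean-field spin glasses. For this model, Ho found the inverse temperature $\beta_G$ beyond which the Gibbs measure cannot be sampled efficiently with Kullback--Leibler divergence $o(N)$. We treat the same question for the spherical mixed $p$-spin glasses themselves, and we also determine the smallest divergence that can be achieved in the hard phase.

Let $F_\beta$ be the free energy, and let $\tilde F_\beta$ be the minimum of the Crisanti--Sommers functional over order parameters that are bounded by $1$ but need not be monotone. We compute $\tilde F_\beta$, and show that $\tilde F_\beta=F_\beta$ exactly up to an explicit threshold $\beta_G$. a) For every mixture and every $\beta$, an annealed Langevin algorithm achieves divergence at most $(F_\beta-\tilde F_\beta+o(1))N$ in polynomial time. b) No Lipschitz algorithm does better. We prove b) under a condition that holds for all pure models at every temperature, and for all mixtures at low temperature. For the pure $p$-spin model with $p\geq3$, $\beta_G$ is the dynamical transition, and simulated annealing is an optimal Lipschitz sampler at every temperature.

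The method also proves, in time average, the formula of Cugliandolo and Kurchan for the limiting energy of Langevin dynamics at every temperature below the dynamical transition.

\paragraph{MSC2020 subject classifications:} 68Q17, 82D30, 60K35, 82C44.
\end{abstract}

\section{Introduction}\label{sec:intro}

The spherical mixed $p$-spin model is the centered Gaussian process $H$ on the sphere of radius $\sqrt N$ in $\R^N$ with covariance
\[
\E[H(x)H(y)]=N\,\xi\Big(\frac{x\cdot y}N\Big),
\]
where $\xi$ is a polynomial with nonnegative coefficients. Its Gibbs measure has density proportional to $e^{\beta H}$. We ask how small the Kullback--Leibler (KL) divergence between the output of an efficient algorithm and this measure can be.

The continuous random energy model (CREM) replaces the sphere by a binary tree. Addario-Berry and Maillard \cite{ABM} proposed it as a testing ground for algorithmic questions on spin glasses. Ho \cite{Ho} showed that a recursive sampler for the CREM has divergence $(F_\beta-\tilde F_\beta+o(1))N$, where $F_\beta$ is the free energy and $\tilde F_\beta$ is an explicit lower bound for it. Ho also showed that divergence $o(N)$ is out of reach once $\tilde F_\beta<F_\beta$. Both proofs rest on the tree, along which the entropy of a sample splits into a sum over levels.

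No such tree is given on the sphere. We show that the same picture nevertheless holds there, and we identify $\tilde F_\beta$. It is attained by Langevin dynamics on a slowly growing sphere. For a large family of models, including all pure ones, we prove that no Lipschitz algorithm exceeds it. We therefore call $\tilde F_\beta$ the \emph{algorithmic free energy}.

\subsection{Definitions and notation}\label{sec:def}

We write $|x|$ for the Euclidean norm. For $x,y\in\R^N$ we set $\ip xy=x\cdot y/N$ and $\|x\|^2=\ip xx$. Let $\mathrm u$ be the uniform probability measure on $\Sph=\{\|x\|=1\}$, and let $\gamma$ be the standard Gaussian measure on $\R^N$. For $N\times N$ matrices, $\tr$ is the trace divided by $N$, and $\|A\|_F^2=\tr(AA^\top)$. The KL divergence is $\kld PQ=\int\log(\mathrm dP/\mathrm dQ)\dd P$, and $W_2$ is the quadratic Wasserstein distance for $\|\cdot\|$. Unspecified limits are taken as $N\to\infty$, and $o_\PP(1)$ denotes a term that tends to $0$ in probability.

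\paragraph{The model and its Gibbs measure.} Fix a nonzero polynomial $\xi(t)=\sum_{p=2}^Pa_p^2t^p$. The model is \emph{pure} if $\xi(t)=t^p$. The disorder $G=(G^{(p)})_{2\le p\le P}$ consists of tensors $G^{(p)}\in(\R^N)^{\otimes p}$ with independent standard Gaussian entries. The Hamiltonian and its radial derivative are
\[
H(x)=\sum_{p=2}^Pa_pN^{-(p-1)/2}\,G^{(p)}\cdot x^{\otimes p},\qquad \Lambda(x)=\ip x{\nabla H(x)},\qquad x\in\R^N.
\]
The Gibbs measure is $\mu_{\beta,N}=Z_{\beta,N}^{-1}e^{\beta H}\mathrm u$, where $Z_{\beta,N}=\int e^{\beta H}\dd\mathrm u$.

\paragraph{Free energy and algorithmic free energy.} The sequence $\frac1N\log Z_{\beta,N}$ converges in probability to the free energy $F_\beta$, which is given by the Crisanti--Sommers formula (Fact~\ref{fact:CS}). Define
\begin{equation}\label{eq:Ftilde}
\phi_{\beta,s}(t)=\frac1{s-t}-\frac1s+\beta^2\big(\xi'(s)-\xi'(t)\big),\qquad
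\tilde F_\beta=\frac12\int_0^1\min_{0\le t<s}\phi_{\beta,s}(t)\dd s .
\end{equation}
Proposition~\ref{prop:compare} shows that $\tilde F_\beta$ is what the Crisanti--Sommers formula gives when the order parameter is no longer required to be monotone. In particular $\tilde F_\beta\le F_\beta$.

\paragraph{The threshold.} Let $q_\beta$ be the smallest minimizer of $\phi_{\beta,1}$ on $[0,1)$. Let $t_*$ be the largest $t\in[0,1]$ such that $(\xi'')^{-1/2}$ is concave on $(0,t)$. Set
\begin{equation}\label{eq:betaG}
\beta_G=\sup\{\beta:q_\beta\le t_*\},\qquad
\beta_d=\sup\{\beta:q_\beta=0\}=\inf_{0<t<1}\Big(\frac t{(1-t)\xi'(t)}\Big)^{1/2}.
\end{equation}
By Proposition~\ref{prop:compare}, $\tilde F_\beta=F_\beta$ if and only if $\beta\le\beta_G$. We have $\beta_G=\infty$ exactly when $(\xi'')^{-1/2}$ is concave on $(0,1)$. If $a_2=0$, then $t_*=0$, and $\beta_G$ equals the \emph{dynamical threshold} $\beta_d$ of \cite{CHS}.

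\paragraph{Algorithms.} We use a relaxed form of the class introduced by Huang and Sellke \cite{HS1}. Sequences may be indexed by any infinite set of values of $N$.

\begin{definition}[Lipschitz algorithm]\label{def:Lip}
A sequence of random vectors $x=x_N\in\R^N$, defined jointly with $G$, is \emph{Lipschitz} if there are standard Gaussian vectors $\omega=\omega_N$ of any finite dimension, independent of $G$, maps $\cA=\cA_N$, and numbers $\ell_N\to0$ such that
\[
\|\cA(g)-\cA(g')\|\le\ell_N|g-g'|\quad\text{for all }g,g',\qquad \E\|x-\cA(G,\omega)\|^2\to0 .
\]
Several sequences are \emph{jointly Lipschitz} if the same $\omega$ serves for all of them. A \emph{Lipschitz algorithm} is a Lipschitz sequence with values in $\Sph$. Its \emph{output law} is its conditional law given $G$.
\end{definition}

In Euclidean terms, the Lipschitz constant may be as large as $o(\sqrt N)$. The class contains gradient methods and approximate message passing with a bounded number of iterations, and Langevin dynamics run for time $o(\log N)$.

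\paragraph{Langevin dynamics.} Fix a smooth function $\varrho$ on $[0,\infty)$ that is a positive constant near $0$, with $\varrho(r)\ge r$ everywhere and $\varrho(r)=r$ for $r\ge1/2$. Let $\pi(x)=x/\varrho(\|x\|)$, a smooth version of the projection on $\Sph$. For $s\in[0,1]$ put $V_s(x)=\beta H(\sqrt s\,\pi(x))-|x|^2/2$, and consider
\begin{equation}\label{eq:Langevin}
\mathrm dx_t=\nabla V_{s(t)}(x_t)\dd t+\sqrt2\dd B_t ,
\end{equation}
where $B$ is an independent Brownian motion. The schedule $s(t)$ will be constant or equal to $t/T$. While $\|x_t\|\ge1/2$, the process $\pi(x_t)$ is the usual Langevin dynamics on $\Sph$ for $\beta H(\sqrt s\,\cdot)$, run at speed $\|x_t\|^{-2}$. This speed will always be $1+o(1)$.

\subsection{Main results}\label{sec:results}

\subsubsection{Every temperature: annealing attains $\tilde F_\beta$}

Fix $T>1$ and an integer $n\geq T$. The vectors $z,g_0,\dots,g_n$ below are drawn independently from $\gamma$.

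\begin{center}
\begin{algorithm}[H]
\caption{Annealing on a growing sphere}\label{alg}
\For{$k=0,\dots,n-1$}{replace $z$ with $z+\frac Tn\nabla V_{k/n}(z)+\sqrt{2T/n}\,g_k$\;}
set $y=\sqrt{1-1/T}\,z+\sqrt{1/T}\,g_n$\;
output $y/\|y\|$\;
\end{algorithm}
\end{center}

\noindent For a pure model $\beta H(\sqrt s\,\cdot)=\beta s^{p/2}H$, so this is ordinary simulated annealing.

\begin{theorem}[Annealing]\label{thm:alg}
Let $\xi$ and $\beta>0$ be arbitrary. Let $T=T_N\to\infty$ and $n=n_N$ satisfy $T=o(\log\min(n,N))$. Then Algorithm~\ref{alg} is Lipschitz, and its output law $\tilde\mu_{\beta,N}$ satisfies
\[
\frac1N\kld{\tilde\mu_{\beta,N}}{\mu_{\beta,N}}\le F_\beta-\tilde F_\beta+o_\PP(1).
\]
\end{theorem}

The algorithm evaluates $\nabla H$ only $n$ times. Together with Proposition~\ref{prop:compare}, the theorem gives the following.

\begin{corollary}[Efficient sampling]\label{cor:eff}
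Let $\beta\le\beta_G$ and let $n_N\to\infty$ arbitrarily slowly. The Gibbs measure can be sampled with KL divergence $o(N)$, in probability, using $n_N$ gradient evaluations. If $(\xi'')^{-1/2}$ is concave, this holds for every $\beta$.
\end{corollary}

\subsubsection{Supercritical regime $\beta>\beta_G$: hardness with the exact constant}

The converse uses the following condition on $(\xi,\beta)$:
\begin{equation}\label{eq:U}
\big\{t\in(0,1):\xi'''(t)<2\beta\,\xi''(t)^{3/2}\big\}\ \text{is an interval, possibly empty.}\tag{U}
\end{equation}
It holds for every $\beta$ when $(\xi'')^{-1/2}$ is convex or concave, because $\xi'''/(\xi'')^{3/2}$ is then monotone. This covers all pure models, and all mixtures of degrees $\{2,3\}$ or $\{3,4\}$. It also holds for every $\xi$ once $\beta$ is large. Indeed, that ratio is bounded away from the origin, and near the origin it is bounded or decreasing.

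\begin{theorem}[Hardness]\label{thm:hard}
Assume \eqref{eq:U}. The output law $\tilde\mu_N$ of any Lipschitz algorithm satisfies
\[
\frac1N\kld{\tilde\mu_N}{\mu_{\beta,N}}\ge F_\beta-\tilde F_\beta-o_\PP(1).
\]
If $\beta>\beta_G$, then $F_\beta-\tilde F_\beta>0$, and there is $c=c(\xi,\beta)>0$ such that $\PP(W_2(\tilde\mu_N,\mu_{\beta,N})\ge c)\to1$.
\end{theorem}

Thus Algorithm~\ref{alg} is optimal to leading order. The Wasserstein bound also excludes approximation in total variation. The same tools describe the dynamics at a fixed temperature.

\begin{theorem}[Threshold energy]\label{thm:CK}
Assume \eqref{eq:U} and $\beta>\beta_d$. Let $x_t$ solve \eqref{eq:Langevin} with $s(t)=1$, from $x_0\sim\gamma$ independent of $G$. If $T\to\infty$ and $T=o(\log N)$, then
\[
\frac1T\int_0^T\E\big|\beta\Lambda(\pi(x_t))-\phi_{\beta,1}(q_\beta)\big|\dd t\to0 .
\]
\end{theorem}

\begin{remark}[Pure models]\label{rem:pure}
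Let $\xi(t)=t^p$ with $p\ge3$. Then $\beta_G^2=\beta_d^2=(p-1)^{p-1}/(p(p-2)^{p-2})$. For $\beta>\beta_d$, $q=q_\beta$ is the larger root in $(0,1)$ of $\beta^2p(p-1)q^{p-2}(1-q)^2=1$. Since $\Lambda=pH/N$, Theorem~\ref{thm:CK} says that the energy $H/N$ converges in time average to
\[
e_\beta=\beta\big[1-q^p+(p-2)(1-q)q^{p-1}\big].
\]
This is the value predicted by Cugliandolo and Kurchan \cite{CK}. A change of variable in \eqref{eq:Ftilde} gives $\partial_\beta\tilde F_\beta=e_\beta$. Integrating from $\tilde F_{\beta_d}=\beta_d^2/2$, and writing $E_\infty=2\sqrt{(p-1)/p}$, we get
\[
\tilde F_\beta=\Big[\frac{\log(p-1)}2-\frac{p-2}p\Big]+\Big[\beta q^{p/2}E_\infty+\frac{\log(1-q)}2+\frac{\beta^2}2\big(1-q^p-p(1-q)q^{p-1}\big)\Big].
\]
The first bracket is the complexity of the critical points of energy $E_\infty$ \cite{ABC}. The second is the Thouless--Anderson--Palmer (TAP) free energy of one of them. So the best sampler collects exactly the total weight of these threshold states.
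\end{remark}

\subsection{Discussion and related work}

For a CREM with variance profile $a$, the quantity $\tilde F_\beta$ of \cite{Ho} can be written as the infimum of $\int_0^1(\log2/\zeta+\zeta\beta^2a/2)$ over all functions $\zeta$ with values in $(0,1]$. Restricting to nondecreasing $\zeta$ gives the free energy. Proposition~\ref{prop:compare} is the same statement on the sphere, and it is the reason for our notation.

At zero temperature the problem is one of optimization. Subag \cite{Subag} reached the energy $\int_0^1\sqrt{\xi''}$. El Alaoui, Montanari and Sellke \cite{EMS1} introduced the zero-temperature Parisi formula with non-monotone order parameters. Huang and Sellke \cite{HS1,HS2} proved the matching bound for Lipschitz algorithms through the branching overlap gap property. One checks from \eqref{eq:Ftilde} that $\tilde F_\beta/\beta\to\int_0^1\sqrt{\xi''}$ as $\beta\to\infty$, so our results are a positive-temperature counterpart of that theory. The additional difficulty is to control the entropy of an algorithm.

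At high temperature, Huang, Montanari and Pham \cite{HMP} and Huang, Mohanty, Rajaraman and Wu \cite{HMRW} sample in total variation when $\beta^2\xi''(t)<(1-t)^{-2}$ on $[0,1)$. Their notion of accuracy is much finer than ours, but for pure models their condition stops strictly before $\beta_d$. Hardness beyond $\beta_d$ has long been expected because of shattering \cite{CHS,BJ}. El Alaoui, Montanari and Sellke \cite{EMS2} proved hardness in Wasserstein distance, for a wider class of stable algorithms than ours, when $p$ is large and $\beta$ lies in part of the shattered phase. Du, Huang, Mohanty and Rajaraman \cite{DHMR} list the location of the sampling threshold as an open direction. For the Sherrington--Kirkpatrick model at low temperature, a law with sublinear KL divergence is constructed in \cite{OAI} by incremental message passing. We know of no earlier determination of the optimal divergence in a hard phase of a $p$-spin model.

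Sellke \cite{Sellke} proved that Langevin dynamics for pure models reaches the energy $E_\infty$ up to an error that vanishes as $\beta\to\infty$. Theorem~\ref{thm:CK} gives the exact value for each $\beta>\beta_d$.

\paragraph{Method and origin of the ideas.} Langevin dynamics increases the free energy of a law at a rate equal to its relative Fisher information. So slow annealing has small Fisher information at most times, and an \emph{optimal} algorithm can be assumed to have small Fisher information too. We show that at squared radius $s$ the radial derivative of such a law equals $s\phi_{\beta,s}(t)$ for some $t$. Integration over $s$ then gives Theorem~\ref{thm:alg}. If $t>0$, the local barycenter of the law is a critical point of $H$ on a smaller sphere, and a Lipschitz algorithm can only find a marginal one. This determines $t$, and with it the derivative in $s$ of the optimal free energy.

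Several ingredients come from earlier work. Laws with small Fisher information are the locally stationary distributions of \cite{LMRRW}. The control of fluctuation--dissipation violations by entropy production is due to Cugliandolo, Dean and Kurchan \cite{CDK}. Equation~\eqref{eq:MCT} below goes back to \cite{CHS,CK} and was studied rigorously in \cite{BDG,DGM}; for its link with non-crossing pairings see \cite{GM}. Uniform control of the Hessian by concentration at speed $N^2$ is used in \cite{Subag}. Proposition~\ref{prop:marginal} is a version, for general Lipschitz sequences, of the theorem of Huang and Sellke \cite{HS3} that Langevin dynamics does not find stable local optima.

\paragraph{Further direction.} We expect Theorem~\ref{thm:hard} to hold without \eqref{eq:U}, but we have not proved this. The condition is used only in Lemma~\ref{lem:unique}, to exclude a second local minimum of $\phi_{\beta,s}$. We also expect the Parisi formula over non-monotone order parameters bounded by $1$ to play the same role for Ising spins. Our hardness result says nothing about algorithms outside Definition~\ref{def:Lip}. For some other spin glass models, unstable algorithms do sample in the shattered phase \cite{ZSSJ}.

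\paragraph{Outline.} Section~\ref{sec:prelim} defines the free energy of an algorithm and collects standard estimates. Section~\ref{sec:local} describes locally stationary laws. Theorem~\ref{thm:alg} is proved in Section~\ref{sec:alg}, and Theorems~\ref{thm:hard} and~\ref{thm:CK} in Section~\ref{sec:hard}. Appendix~\ref{app:compare} compares $\tilde F_\beta$ with $F_\beta$. Appendix~\ref{app:hess} contains the random matrix estimates.

\section{The free energy of an algorithm}\label{sec:prelim}

Replacing $a_p$ by $\beta a_p$, we assume from now on that $\beta=1$, and we drop $\beta$ from the notation. Constants $C$ do not depend on $N$.

\paragraph{Truncation of the disorder.} Consider the norm
\[
K(G)=\max_p\ \sup_{\|y_1\|,\dots,\|y_p\|\le1}N^{-(p+1)/2}\,G^{(p)}\cdot(y_1\otimes\dots\otimes y_p).
\]
By the usual net argument, every moment of $K(G)$ is bounded in $N$, and $\PP(K(G)>K_0)\le e^{-N}$ for a constant $K_0$. On the ball $\|x\|\le2$, the quantities $H/N$, $\nabla H$ (in $\|\cdot\|$) and $\nabla^2H$ (in operator norm) are bounded by $CK(G)$, and they are $CK(G)$-Lipschitz for $\|\cdot\|$. As functions of $G$, both $H/N$ and $\nabla H$ are $CN^{-1/2}$-Lipschitz on that ball.

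Let $\hat G$ be the Euclidean projection of $G$ on the convex set $\{K\le K_0\}$. It is a $1$-Lipschitz function of $G$. \emph{Unless stated otherwise, $H$ is from now on built from $\hat G$.} Since $\hat G=G$ with probability at least $1-e^{-N}$, this does not affect the theorems.

The Hessians at any given points behave as a semicircular family, uniformly in the points. Let $\mathrm{NC}_2(k)$ be the set of non-crossing pairings of $\{1,\dots,k\}$.

\begin{lemma}\label{lem:hess}
\begin{enumerate}[(i)]
\item For every $k$, in probability,
\[
\sup_{\|y_1\|,\dots,\|y_k\|\le2}\Big|\tr\big(\nabla^2H(y_1)\cdots\nabla^2H(y_k)\big)-\sum_{\mathfrak p\in\mathrm{NC}_2(k)}\prod_{\{i,j\}\in\mathfrak p}\xi''(\ip{y_i}{y_j})\Big|\to0 .
\]
\item For every $\eps>0$ there is $k$ such that, with probability tending to $1$, for all $\|y\|\le1$ the matrix $\nabla^2H(y)$ has at most $k$ eigenvalues above $2\sqrt{\xi''(\|y\|^2)}+\eps$.
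\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:hess}. We call a sequence $x$ \emph{admissible} if it is Lipschitz and $\E(\|x\|-1)^2\to0$.

\begin{lemma}\label{lem:closure}
\begin{enumerate}[(i)]
\item If $x,y$ are jointly Lipschitz and $\|x\|,\|y\|\le C$, then $\operatorname{Var}\ip xy\to0$.
\item Let $x_t$ solve \eqref{eq:Langevin} from an admissible $x_0$. If $t=t_N$ is bounded or grows slowly enough, then $x_t$ is admissible. Finitely many sequences of the forms $x_t$ and $\E[\pi(x_t)\mid G,x_0]$ are then jointly Lipschitz. If $x_0\sim\gamma$ is independent of $G$, then $t_N=o(\log N)$ is slow enough.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Project the approximating maps on the ball of radius $C$ and apply the Gaussian Poincar\'e inequality.

(ii) The drift is $-x$ plus a field bounded in $\|\cdot\|$. It is $C$-Lipschitz in $x$ and in $s$, and $CN^{-1/2}$-Lipschitz in $G$. Consider the Euler scheme with step $h\le 1$ up to time $t$, driven by standard Gaussian vectors $(g_k)$. By Gr\"onwall's lemma and the Cauchy--Schwarz inequality,
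\begin{equation}\label{eq:Euler}
\text{it is $Ce^{Ct}$-Lipschitz in $x_0$ and $Ce^{Ct}N^{-1/2}$-Lipschitz in $(G,(g_k))$,}
\end{equation}
and its mean square distance to $x_t$, given $(G,x_0)$, is at most $Ce^{Ct}h(1+\|x_0\|^2)$. Taking $h$ small gives the Lipschitz claims, since averaging over $(g_k)$ preserves \eqref{eq:Euler}.

For $\|x\|\ge1/2$, the function $H(\sqrt s\,\pi(x))$ does not depend on $\|x\|$. So until it hits $1/2$, the process $\|x_t\|$ has the law of the norm of an Ornstein--Uhlenbeck process. That norm stays $1+o_\PP(1)$ up to time $\log N$. Finally, $x_t$ is within distance $C$ of the Ornstein--Uhlenbeck process started at $x_0$ and driven by $B$, so $\|x_t\|^2$ is uniformly integrable.
\end{proof}

\paragraph{Free energy and Fisher information.} For a law $\nu$ on $\R^N$ let $\cD(\nu)=\frac1N\kld\nu\gamma$. Let $x$ be a random vector, and let $\nu_x$ be its conditional law given $G$, identified with its Lebesgue density. Define
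\[
\cF_s(x)=\frac1N\E H(\sqrt s\,\pi(x))-\E\cD(\nu_x),\qquad
\cI_s(x)=\E\big\|\nabla\log\nu_x(x)-\nabla V_s(x)\big\|^2 .
\]
Up to an additive constant, $-N\cF_s(x)$ is the mean relative entropy of $\nu_x$ with respect to $e^{V_s}$. The entropy dissipation identity for the Fokker--Planck equation (see \cite[Chapter~5]{BGL}) therefore reads as follows. If $\E\cD(\nu_{x_0})<\infty$, then along \eqref{eq:Langevin},
\begin{equation}\label{eq:second}
\cF_{s(T)}(x_T)-\cF_{s(0)}(x_0)=\int_0^T\Big(\cI_{s(t)}(x_t)+\frac{s'(t)}{2s(t)}\,\E\Lambda\big(\sqrt{s(t)}\,\pi(x_t)\big)\Big)\dd t .
\end{equation}
The last term comes from $\partial_sH(\sqrt s\,y)/N=\Lambda(\sqrt s\,y)/(2s)$. This is bounded by $C$ for $\|y\|\le1$, because all degrees are at least $2$.

\paragraph{Smoothing.} For a fixed disorder put $\Psi_G(\nu)=\frac1N\int H\circ\pi\dd\nu-\cD(\nu)$, so that $\cF_1(x)=\E\Psi_G(\nu_x)$. For $\eps\in(0,1)$, let $\nu^\eps$ be the law of $\sqrt{1-\eps}\,x+\sqrt\eps\,g$, where $x\sim\nu$ and $g\sim\gamma$ are independent.

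\begin{lemma}\label{lem:smooth}
If $\int\|x\|^2\dd\nu$ and $\int\|x\|^2\dd\nu'$ are at most $M$, then, with $C$ depending on $M$,
\[
\Psi_G(\nu^\eps)\ge\Psi_G(\nu)-C\sqrt\eps,\qquad
|\Psi_G(\nu^\eps)-\Psi_{G'}(\nu'^\eps)|\le\frac C\eps W_2(\nu,\nu')+\frac C{\sqrt N}|G-G'| .
\]
\end{lemma}

\begin{proof}
The energy terms satisfy these bounds because $H\circ\pi/N$ is Lipschitz in $x$ and in $G$. Since $\gamma^\eps=\gamma$, data processing gives $\cD(\nu^\eps)\le\cD(\nu)$. Polyanskiy and Wu \cite[Propositions~1 and~2]{PW} show that the differential entropies of $\nu^\eps$ and $\nu'^\eps$ differ by at most $CN\eps^{-1}W_2(\nu,\nu')$. Their second moments differ by at most $CW_2(\nu,\nu')$. This gives the bound on $\cD(\nu^\eps)-\cD(\nu'^\eps)$.
\end{proof}

The link with the Gibbs measure is the identity, valid for every law $\rho$ on $\Sph$,
\begin{equation}\label{eq:Gibbs}
\kld\rho{\mu_N}=\log Z_N-\int H\dd\rho+\kld\rho{\mathrm u}.
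\end{equation}

\section{Locally stationary laws}\label{sec:local}

This section describes admissible sequences with vanishing Fisher information. The first proposition computes their radial derivative.

\begin{proposition}\label{prop:plateau}
Let $x$ be admissible with $\cI_1(x)\to0$. Along a subsequence, there is $q\in[0,1)$ such that
\[
\E\Lambda(\pi(x))\to\phi_1(q),\qquad\phi_1(q)=\min_{q\le t<1}\phi_1(t).
\]
\end{proposition}

The second shows that the local barycenter solves the TAP equation. It is needed only in Section~\ref{sec:hard}.

\begin{proposition}\label{prop:TAP}
In the setting of Proposition~\ref{prop:plateau}, let $\kappa=(1-q)^{-1}+(1-q)\xi''(q)$. Along a further subsequence, there is a Lipschitz sequence $m$ such that
\[
\|m\|\le1,\qquad\E\|m\|^2\to q,\qquad\E\|\nabla H(m)-\kappa m\|^2\to0 .
\]
\end{proposition}

\begin{remark}\label{rem:scale}
For $s\in(0,1]$, the function $H(\sqrt s\,\cdot)$ is the Hamiltonian of the mixture $\xi(s\,\cdot)$. For that mixture the function $\phi_1$ becomes $q\mapsto s\phi_s(sq)$. So if $x$ is admissible and $\cI_s(x)\to0$, then along a subsequence $s^{-1}\E\Lambda(\sqrt s\,\pi(x))\to\phi_s(t)$, where $t=sq$ minimizes $\phi_s$ on $[t,s)$.
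\end{remark}

\subsection{Proof of Proposition~\ref{prop:plateau}}\label{sec:plateau}

Write $V=V_1$. Let $x_t$ solve \eqref{eq:Langevin} with $s(t)=1$ and $x_0=x$, and set $\sigma_t=\pi(x_t)$. Let $P_t$ be the semigroup of $L=\Delta+\nabla V\cdot\nabla$, and put $m_t=P_t\pi$. Functions on $\R^N$ may depend on $G$. They are evaluated at $x_0$ when no argument is shown, so $m_0=\sigma_0$. The symbol $D$ denotes the Jacobian in $x$.

\paragraph{Step 1: integration by parts.} Let $\mathsf s=\nabla\log\nu_x-\nabla V$, so that $\E\|\mathsf s\|^2\to0$. For smooth $f,g$ with bounded derivatives, and $g$ bounded,
\begin{equation}\label{eq:IBP}
\E[g\,Lf]=-\E[\nabla g\cdot\nabla f]-\E[g\,\nabla f\cdot\mathsf s].
\end{equation}
The operator norm of $\nabla^2V$ is at most $C$. Hence the matrices
\[
J_t=\partial x_t/\partial x_0,\qquad Dm_t=\E[D\pi(x_t)J_t\mid G,x_0]
\]
have operator norm at most $Ce^{Ct}$. Let $U$ be a smooth vector field with $\|U\|\le C$, whose derivatives are bounded for each $N$. Apply \eqref{eq:IBP} to the coordinates of $m_t$ and $U$, and use $\partial_tm_t=Lm_t$. The last term sums to $\E\ip U{Dm_t\,\mathsf s}$, which tends to $0$. So, locally uniformly in $t$,
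\begin{equation}\label{eq:FDT}
\frac{\mathrm d}{\mathrm dt}\E\ip{m_t}U=-\E\tr(Dm_t\,DU^\top)+o(1).
\end{equation}

\paragraph{Step 2: the correlation function.} Take $U=m_u$ in \eqref{eq:FDT}. The functions $(t,u)\mapsto\E\ip{m_t}{m_u}$ are locally Lipschitz uniformly in $N$, and their two partial derivatives differ by $o(1)$. Along a subsequence there are therefore a continuous function $Q$ and a number $\lambda$ such that
\begin{equation}\label{eq:Q}
\E\ip{m_t}{m_u}\to Q(t+u)\ \text{ locally uniformly},\qquad1+\E\Lambda(\sigma_0)\to\lambda .
\end{equation}
We have $Q(0)=1$ and $Q(2t)=\lim\E\|m_t\|^2\ge0$. For $t<t'$, \eqref{eq:FDT} also gives
\begin{equation}\label{eq:decay}
Q(2t)-Q(2t')=2\lim_{N\to\infty}\int_t^{t'}\E\|Dm_u\|_F^2\dd u .
\end{equation}
So $Q$ is nonincreasing. Let $q\ge0$ be its limit at infinity.

Let $f$ be smooth and $C$-Lipschitz for $\|\cdot\|$. Then $|\nabla P_uf|\le Ce^{Cu}N^{-1/2}$, and \eqref{eq:IBP} with $g=1$ shows that $\E f(x_u)-\E f(x_0)\to0$. We apply this to $f=\Lambda\circ\pi$ and to $f=\ip\pi{m_t}$. Together with Lemma~\ref{lem:closure}, it gives, for all $t,u\ge0$,
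\begin{equation}\label{eq:TTI}
1+\Lambda(\sigma_t)\to\lambda,\qquad\ip{\sigma_t}{\sigma_u}\to Q(|t-u|)\qquad\text{in probability.}
\end{equation}

\paragraph{Step 3: the response function.} For $\|x\|\ge1/2$ and $\sigma=x/\|x\|$, differentiation gives
\begin{equation}\label{eq:derivV}
\nabla V(x)=\frac{\nabla H(\sigma)-\Lambda(\sigma)\sigma}{\|x\|}-x,\qquad
\nabla^2V(x)=\frac{\nabla^2H(\sigma)-\Lambda(\sigma)I}{\|x\|^2}-I+E(x),
\end{equation}
where $E(x)$ has rank at most $2$ and bounded norm. Put $A_t=\nabla^2H(\sigma_t)$. The matrices $\nabla^2V(x_t)-(A_t-\lambda I)$ and $D\pi(x_t)-I$ are bounded in operator norm, and they tend to $0$ in $\|\cdot\|_F$ in probability. Since $\partial_tJ_t=\nabla^2V(x_t)J_t$, Duhamel's formula yields
\begin{equation}\label{eq:Dyson}
\E\|D\pi(x_t)J_t-e^{-\lambda t}Y_t\|_F^2\to0,\qquad
Y_t=\sum_{k\ge0}\int_{0<t_1<\dots<t_k<t}A_{t_k}\cdots A_{t_1}\dd t_1\cdots\mathrm dt_k .
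\end{equation}
The $k$-th term has operator norm at most $(Ct)^k/k!$. By Lemma~\ref{lem:hess}(i), \eqref{eq:TTI} and dominated convergence, $e^{-\lambda t}\tr Y_t$ converges in $L^1$ to
\[
R(t)=e^{-\lambda t}\sum_{k\ge0}\int_{0<t_1<\dots<t_k<t}\ \sum_{\mathfrak p\in\mathrm{NC}_2(k)}\prod_{\{i,j\}\in\mathfrak p}\xi''\big(Q(|t_i-t_j|)\big)\dd t_1\cdots\mathrm dt_k .
\]
More generally, let $y$ be a random vector with $\|y\|\le2$ such that $\ip y{\sigma_v}\to c(v)$ in probability for every $v$, where $c$ is deterministic. In the expansion of $\tr(Y_t\nabla^2H(y))$, the last factor is paired with some $A_v$. A non-crossing pairing then splits into a pairing of the times in $(0,v)$ and a pairing of the times in $(v,t)$. Therefore
\begin{equation}\label{eq:insert}
e^{-\lambda t}\,\E\tr\big(Y_t\nabla^2H(y)\big)\to\int_0^t\xi''(c(v))R(v)R(t-v)\dd v .
\end{equation}
We have $\partial_t\tr Y_t=\tr(Y_tA_t)$. Taking $y=\sigma_t$ in \eqref{eq:insert} gives the first equation below, and taking $U=\pi$ in \eqref{eq:FDT} gives the second:
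\begin{equation}\label{eq:MCT}
R'(t)=-\lambda R(t)+\int_0^t\xi''(Q(v))R(v)R(t-v)\dd v,\qquad Q'(t)=-R(t),\qquad R(0)=1 .
\end{equation}

\paragraph{Step 4: the value of $\lambda$.} Since $Q$ is nonincreasing, $R\ge0$ and $\int_0^\infty R=1-q$. Since $R(0)=1$, we have $q<1$. The function $M=\xi''(Q)R$ is nonnegative, and $\int_0^tM=\xi'(1)-\xi'(Q(t))$. Integrating \eqref{eq:MCT} gives
\begin{equation}\label{eq:integrated}
\lambda(1-Q(t))=1-R(t)+\int_0^tM(v)\big(1-Q(t-v)\big)\dd v .
\end{equation}
Let $t\to\infty$ along a sequence on which $R(t)\to0$. By monotone convergence,
\begin{equation}\label{eq:lambda}
\lambda=\frac1{1-q}+\xi'(1)-\xi'(q)=1+\phi_1(q).
\end{equation}
For finite $t>0$, we use $R(t)\ge0$ and $Q(t-v)\ge Q(t)$ in \eqref{eq:integrated}, and obtain $\lambda\le1+\phi_1(Q(t))$. Since $Q$ takes every value in $(q,1)$, the proposition follows.\qed

\subsection{Proof of Proposition~\ref{prop:TAP}}

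We keep the notation of Section~\ref{sec:plateau} and put $\chi=1-q$. By \eqref{eq:Q}, \eqref{eq:decay}, Lemma~\ref{lem:closure} and a diagonal argument, there are times $t_N\to\infty$ such that $m=m_{t_N}$ is Lipschitz, jointly with the $\sigma_v$, and
\[
\E\|Dm\|_F^2\to0,\qquad\E\|m\|^2\to q,\qquad\E\ip m{\sigma_0}\to q .
\]
Let $w=\nabla H(m)-\kappa m$. Then $\|w\|\le C$ and $\E\|Dw\|_F^2\to0$. Pass to a subsequence on which $\E\ip w{\sigma_0}$ has a limit $b$. By \eqref{eq:FDT} with $U=m$ and $U=w$, for every fixed $v$,
\begin{equation}\label{eq:frozen}
\E\ip{m_v}m\to q,\qquad\E\ip{m_v}w\to b,\qquad\E\|m_v-m\|^2\to Q(2v)-q .
\end{equation}
Letting $v\to\infty$ shows that $\E\ip mw\to b$ as well.

Fix $\theta\in[0,1]$ and a real number $a$ so small that $\|aw\|\le1$. Set
\[
y=m+aw+\theta(\sigma_0-m),\qquad r=q+ab .
\]
Since $y$ is a function of $(G,x_0)$, we have $\E\ip y{\sigma_v}=\E\ip y{m_v}$. By \eqref{eq:frozen} and Lemma~\ref{lem:closure}(i), $\ip y{\sigma_v}$ tends in probability to $c(v)=r+\theta(Q(v)-q)$. The field $U=\nabla H(y)$ satisfies $\E\|DU-\theta\nabla^2H(y)\|_F^2\to0$. So \eqref{eq:FDT}, \eqref{eq:Dyson} and \eqref{eq:insert} give
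\[
\E\ip{\sigma_0-m_t}{\nabla H(y)}\to\theta\int_0^t\!\int_0^u\xi''(c(v))R(v)R(u-v)\dd v\dd u .
\]
Now let $t\to\infty$. On the left we use the last limit in \eqref{eq:frozen}. On the right we use $\int_0^\infty R=\chi$ and $c'=-\theta R$. The result is
\[
\E\ip{\sigma_0-m}{\nabla H(y)}\to\chi\big(\xi'(r+\theta\chi)-\xi'(r)\big).
\]
The left side equals $\partial_\theta\E H(y)/N$. Integrating over $\theta\in[0,1]$,
\[
\frac1N\E\big[H(\sigma_0+aw)-H(m+aw)\big]\to\xi(r+\chi)-\xi(r)-\chi\xi'(r).
\]
Both sides are polynomials in $a$ of degree at most $P$, so their derivatives at $a=0$ converge. With \eqref{eq:lambda} this gives
\begin{equation}\label{eq:Onsager}
\E\ip{\nabla H(\sigma_0)-\nabla H(m)}w\to b\big(\xi'(1)-\xi'(q)-\chi\xi''(q)\big)=b(\lambda-\kappa).
\end{equation}
Finally, apply \eqref{eq:IBP} to the coordinates of $x$ and $w$. It gives $\E\ip{\nabla V}w=-\E\tr Dw-\E\ip w{\mathsf s}\to0$. By \eqref{eq:derivV} and \eqref{eq:TTI}, this means that $\E\ip{\nabla H(\sigma_0)}w\to\lambda b$. Subtracting \eqref{eq:Onsager}, we get $\E\ip{\nabla H(m)}w\to\kappa b$. Hence
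\[
\E\|w\|^2=\E\ip{\nabla H(m)}w-\kappa\,\E\ip mw\to0 ,
\]
as claimed.\qed

\section{Asymptotics of the KL divergence under annealing}\label{sec:alg}

This section proves Theorem~\ref{thm:alg}. We first treat the dynamics in continuous time.

\begin{proposition}\label{prop:anneal}
Let $T\to\infty$ with $T=o(\log N)$. Let $x_t$ solve \eqref{eq:Langevin} with $s(t)=t/T$, from $x_0\sim\gamma$ independent of $G$. Then $\liminf\cF_1(x_T)\ge\tilde F$.
\end{proposition}

\begin{proof}
Since $\cF_0(x_0)=0$, identity \eqref{eq:second} becomes
\[
\cF_1(x_T)=T\int_0^1\cI_s(x_{sT})\dd s+\int_0^1\frac1{2s}\,\E\Lambda\big(\sqrt s\,\pi(x_{sT})\big)\dd s .
\]
The left side is at most $C$, and the second integrand is bounded. So $\int_0^1\cI_s(x_{sT})\dd s\le C/T$. Every subsequence therefore has a further subsequence along which $\cI_s(x_{sT})\to0$ for almost every $s$. For such an $s$, the sequence $x_{sT}$ is admissible by Lemma~\ref{lem:closure}. By Remark~\ref{rem:scale}, every limit point of the second integrand is at least $\frac12\min\phi_s$. We drop the first integral, which is nonnegative, and apply Fatou's lemma.
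\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Let $z$ be the last iterate of Algorithm~\ref{alg}, and let $\eps=1/T$. Then $z$ is the Euler approximation of $x_T$, and $y$ has conditional law $\nu_z^\eps$. Uniformly in $G$, the laws $\nu_z$ and $\nu_{x_T}$ have bounded second moments, and $\E[\|z-x_T\|^2\mid G]\le Ce^{CT}/n$. In particular the output is within $o(1)$ of $x_T$ in mean square, so the algorithm is Lipschitz.

Let $\Theta(G)=\Psi_G(\nu_z^\eps)$. By Lemma~\ref{lem:smooth} and Proposition~\ref{prop:anneal},
\[
\E\Theta\ge\cF_1(x_T)-CT^{-1/2}-CTe^{CT}n^{-1/2}\ge\tilde F-o(1).
\]
By Lemma~\ref{lem:smooth} and \eqref{eq:Euler}, $\Theta$ is Lipschitz with constant $CTe^{CT}N^{-1/2}\to0$. Hence $\Theta\ge\tilde F-o_\PP(1)$.

The map $y\mapsto y/\|y\|$ sends $\nu_z^\eps$ to the output law $\tilde\mu_N$, and it sends $\gamma$ to $\mathrm u$. So $\kld{\tilde\mu_N}{\mathrm u}\le N\cD(\nu_z^\eps)$. Moreover $y/\|y\|=\pi(y)$ with probability tending to $1$. By \eqref{eq:Gibbs},
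\[
\frac1N\kld{\tilde\mu_N}{\mu_N}\le\frac1N\log Z_N-\Theta+o_\PP(1)\le F-\tilde F+o_\PP(1).\qedhere
\]
\end{proof}

\section{Hardness in the supercritical regime}\label{sec:hard}

This section proves Theorems~\ref{thm:hard} and~\ref{thm:CK}. The basic obstruction is that a Lipschitz sequence cannot find a critical point whose Lagrange multiplier lies strictly above the bulk spectrum of the Hessian.

\begin{proposition}\label{prop:marginal}
Let $m$ be a Lipschitz sequence with $\|m\|\le1$ and $\E\|m\|^2\to q>0$. If $\E\|\nabla H(m)-\kappa m\|^2\to0$ for some $\kappa\in\R$, then $\kappa\le2\sqrt{\xi''(q)}$.
\end{proposition}

The proof is in Section~\ref{sec:marginal}. For $s\in(0,1]$ define
\[
\cQ_s=\Big\{t\in[0,s):\ \phi_s(t)=\min_{[t,s)}\phi_s\ \text{ and }\ t\,\phi_s'(t)=0\Big\}.
\]

\begin{corollary}\label{cor:marginal}
Let $x$ be admissible with $\cI_s(x)\to0$. Every limit point of $s^{-1}\E\Lambda(\sqrt s\,\pi(x))$ belongs to $\phi_s(\cQ_s)$.
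\end{corollary}

\begin{proof}
By Remark~\ref{rem:scale} we may take $s=1$. Let $q$ be given by Proposition~\ref{prop:plateau}. If $q>0$, Propositions~\ref{prop:TAP} and~\ref{prop:marginal} give $(1-q)^{-1}+(1-q)\xi''(q)\le2\sqrt{\xi''(q)}$. This forces equality in the inequality of arithmetic and geometric means. So $(1-q)^{-2}=\xi''(q)$, which means $\phi_1'(q)=0$.
\end{proof}

We will use the function
\begin{equation}\label{eq:S}
S(t)=t+\xi''(t)^{-1/2},\qquad 0<t<1 .
\end{equation}
On $(0,s)$, the derivative $\phi_s'(t)=(s-t)^{-2}-\xi''(t)$ has the sign of $S(t)-s$, and it has finitely many zeros. Condition~\eqref{eq:U} says that $\{S'>0\}$ is an interval.

\begin{lemma}\label{lem:unique}
Assume \eqref{eq:U}. If $0$ does not minimize $\phi_s$, then $\cQ_s$ consists of a single point, the minimizer of $\phi_s$.
\end{lemma}

\begin{proof}
Every minimizer lies in $\cQ_s$, and $0\notin\cQ_s$. At each $t\in\cQ_s$ we thus have $S(t)=s$, and $S>s$ immediately to the right of $t$. Suppose that $t_1<t_2$ both lie in $\cQ_s$. Then $S'$ is positive at a point just after $t_1$, negative at a later point before $t_2$, and positive at a point after $t_2$. This contradicts \eqref{eq:U}.
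\end{proof}

The best free energy available at squared radius $s$ is
\[
\Phi(s)=\sup_{x\text{ admissible}}\ \limsup_{N\to\infty}\cF_s(x).
\]

\begin{proposition}\label{prop:optimal}
Under \eqref{eq:U}, $\Phi(1)\le\tilde F$.
\end{proposition}

The proof is in Section~\ref{sec:optimal}. We first deduce the two theorems.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Let $\cA$ be the map of Definition~\ref{def:Lip}. After projection we may assume $\|\cA\|\le1$. Let $\nu_G$ be the law of $\cA(G,\omega)$ given $G$, so that $W_2(\nu_G,\tilde\mu_N)=o_\PP(1)$. Fix $\eps\in(0,1)$, and let $g\sim\gamma$ be independent of everything else. The sequence $\sqrt{1-\eps}\,\cA(G,\omega)+\sqrt\eps\,g$ is admissible. By Proposition~\ref{prop:optimal}, $\E\Psi_G(\nu_G^\eps)\le\tilde F+o(1)$. Since $W_2(\nu_G,\nu_{G'})\le\ell_N|G-G'|$, Lemma~\ref{lem:smooth} shows that $G\mapsto\Psi_G(\nu_G^\eps)$ is $o(1)$-Lipschitz. Therefore
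\begin{equation}\label{eq:quenched}
\Psi_G(\nu_G^\eps)\le\tilde F+o_\PP(1).
\end{equation}

Let $\rho$ be any law on $\Sph$, and let $\bar\rho$ be the law of $\|g\|\sigma$, where $\sigma\sim\rho$. Then $N\cD(\bar\rho)=\kld\rho{\mathrm u}$ and $W_2(\bar\rho,\rho)=o(1)$. By \eqref{eq:Gibbs} and Lemma~\ref{lem:smooth}, uniformly in $\rho$,
\[
\frac1N\big(\log Z_N-\kld\rho{\mu_N}\big)=\Psi_G(\bar\rho)+o(1)\le\Psi_G(\nu_G^\eps)+C\sqrt\eps+\frac C\eps W_2(\rho,\nu_G)+o(1).
\]
With \eqref{eq:quenched} we obtain, simultaneously for all $\rho$,
\[
\frac1N\kld\rho{\mu_N}+\frac C\eps W_2(\rho,\tilde\mu_N)\ge F-\tilde F-C\sqrt\eps-o_\PP(1).
\]
The first claim follows by taking $\rho=\tilde\mu_N$ and letting $\eps\to0$. For $\beta>\beta_G$ we have $F>\tilde F$ by Proposition~\ref{prop:compare}. The second claim then follows by taking $\rho=\mu_N$ and $\eps$ such that $C\sqrt\eps\le(F-\tilde F)/2$.
\end{proof}

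\begin{proof}[Proof of Theorem~\ref{thm:CK}]
By \eqref{eq:second}, $\int_0^1\cI_1(x_{uT})\dd u\le C/T$. Every subsequence thus has a further subsequence along which $\cI_1(x_{uT})\to0$ for almost every $u$. The assumption $\beta>\beta_d$ says that $0$ does not minimize $\phi_1$. For such $u$, Corollary~\ref{cor:marginal} and Lemma~\ref{lem:unique} give $\E\Lambda(\pi(x_{uT}))\to\min\phi_1$. By Lemma~\ref{lem:closure}(i), $\Lambda(\pi(x_{uT}))$ has the same limit in $L^1$. We conclude by bounded convergence in $u$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:optimal}}\label{sec:optimal}

The function $\Phi$ is finite. It is Lipschitz on $[0,1]$, because $|\partial_s\cF_s(x)|\le C$. We claim that at every $s\in(0,1)$ where it is differentiable,
\begin{equation}\label{eq:envelope}
2\Phi'(s)\in\phi_s(\cQ_s).
\end{equation}

First, the supremum defining $\Phi(s)$ is attained. For each $k$, take an admissible sequence that is optimal within $1/k$. Choose an index $N_k>N_{k-1}$ at which $\cF_s$ is within $2/k$ of $\Phi(s)$, and at which $\ell_N$, the approximation error and $\E(\|x\|-1)^2$ are at most $1/k$. The chosen terms form an admissible sequence $x_0$ with $\cF_s(x_0)\to\Phi(s)$.

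Run \eqref{eq:Langevin} from $x_0$ with the constant schedule $s$. The sequence $x_1$ is admissible, so $\cF_s(x_1)\le\Phi(s)+o(1)$. By \eqref{eq:second}, $\int_0^1\cI_s(x_t)\dd t\to0$. We can therefore choose $t_N\in(0,1]$ such that $x=x_{t_N}$ satisfies
\[
\cI_s(x)\to0,\qquad\cF_s(x)\to\Phi(s).
\]
This sequence is again admissible. By Corollary~\ref{cor:marginal}, along a subsequence $s^{-1}\E\Lambda(\sqrt s\,\pi(x))\to\phi_s(t)$ for some $t\in\cQ_s$.

Now use the same sequence $x$ at a nearby value $s'$. The entropy term is unchanged, so Taylor's formula gives
\[
\Phi(s')\ge\limsup\cF_{s'}(x)\ge\Phi(s)+\tfrac12(s'-s)\phi_s(t)-C_s(s'-s)^2 .
\]
This holds for $s'$ on both sides of $s$, which proves \eqref{eq:envelope}.

The point $0$ minimizes $\phi_s$ if and only if $\xi'(t)\le t/(s(s-t))$ on $[0,s)$. The set of such $s\in(0,1]$ is an interval $(0,s_0]$. By the Gibbs variational principle and Jensen's inequality,
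\[
\Phi(s_0)\le\limsup\frac1N\E\log\int e^{H(\sqrt{s_0}\,\pi(x))}\gamma(\mathrm dx)\le\frac{\xi(s_0)}2=\frac12\int_0^{s_0}\min\phi_s\dd s .
\]
Here we replaced $\hat G$ by $G$, at a cost $o(1)$, before applying Jensen's inequality. For almost every $s>s_0$, \eqref{eq:envelope} and Lemma~\ref{lem:unique} give $\Phi'(s)=\frac12\min\phi_s$. Integrating from $s_0$ to $1$ yields $\Phi(1)\le\tilde F$.\qed

\subsection{Proof of Proposition~\ref{prop:marginal}}\label{sec:marginal}

In this proof the Hamiltonians are built from the untruncated disorder. The hypothesis is unaffected, because $K(G)$ has bounded moments. We may assume that $m=\cA(g)$, where $g=(G,\omega)$ and $\|\cA\|\le1$. We write $\|X\|_2=(\E\|X\|^2)^{1/2}$.

Suppose that $\kappa>\kappa_0>2\sqrt{\xi''(q)}$ for some $\kappa_0$. We will compute how $m$ responds when a small part of $g$ is resampled, and show that this response is too weak to produce the value $\kappa$.

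\paragraph{Step 1: resampling.} For $\eta\in[0,1]$, write $g=\sqrt{1-\eta}\,g_1+\sqrt\eta\,g_2$ with $g_1,g_2$ independent standard Gaussian vectors. Let $H_i$ and $\Lambda_i$ be the Hamiltonian and radial derivative built from $g_i$. Put
\[
\bar m=\E[m\mid g_1],\qquad w=m-\bar m,\qquad\delta=\E\|w\|^2 .
\]
The number $\delta$ is continuous in $\eta$ and vanishes at $\eta=0$. Fix a small $h\in(0,q)$, and choose $\eta=\eta_N$ such that $\eta+\delta=h$. Pass to a subsequence on which $\delta$ converges. By Lemma~\ref{lem:closure}(i), $\E\|w\|^4=\delta^2+o(1)$, and $\|\bar m\|^2$ tends in probability to a constant $r\in(0,q]$. In the estimates below, $C$ does not depend on $h$, and $N$ is large given $h$.

\paragraph{Step 2: linear response.} Let $W=\nabla^2H_1(\bar m)$ and $Z=\nabla H_2(\bar m)$. By Taylor's formula,
\[
\nabla H(m)=\sqrt{1-\eta}\,\nabla H_1(\bar m)+Ww+\sqrt\eta\,Z+e,\qquad\|e\|\le CK(\|w\|^2+\eta),
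\]
where $K$ is the sum of the norms $K(\cdot)$ of the two disorders. In particular $\|e\|_2\le Ch$. We subtract the conditional expectation given $g_1$ and use the hypothesis. This gives
\begin{equation}\label{eq:linear}
\|(\kappa-W)w-\sqrt\eta\,Z\|_2\le Ch .
\end{equation}
Let $\Pi$ be the spectral projector of $W$ on $(-\infty,\kappa_0]$. Let $\Gamma$ be the inverse of $\kappa-W$ on the range of $\Pi$, extended by zero. Both are functions of $g_1$, and $\Gamma$ has norm at most $(\kappa-\kappa_0)^{-1}$.

By Lemma~\ref{lem:hess}(ii), $I-\Pi$ has rank at most a constant $k$ with probability tending to $1$. If $|v|=1$, the Poincar\'e inequality in $g_2$ gives $\E[(v\cdot w)^2\mid g_1]\le N\ell_N^2$. Hence $\E\|(I-\Pi)w\|^2\le k\ell_N^2+o(1)\to0$. Applying $\Gamma$ in \eqref{eq:linear}, we get
\begin{equation}\label{eq:response}
\|w-\sqrt\eta\,\Gamma Z\|_2\le Ch .
\end{equation}
In particular $\delta\le C\eta+Ch^2$. Since $\eta+\delta=h$, it follows that $\eta\ge h/C$ when $h$ is small.

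\paragraph{Step 3: the radial derivative.} The function $\Lambda$ is linear in the disorder, and $\E[g_2\mid g]=\sqrt\eta\,g$. Hence
\begin{equation}\label{eq:first}
\E\Lambda_2(m)=\sqrt\eta\,\E\Lambda(m)=\sqrt\eta\,(\kappa q+o(1)).
\end{equation}
We compute the left side in a second way. Let $Z'=N\nabla\Lambda_2(\bar m)$. We have $\E\Lambda_2(\bar m)=0$, so Taylor's formula and \eqref{eq:response} give
\begin{equation}\label{eq:secondway}
\E\Lambda_2(m)\le\E\ip{Z'}w+Ch\le\sqrt\eta\,\E\ip{Z'}{\Gamma Z}+Ch .
\end{equation}
The degree-$p$ term of $N\Lambda_2$ is $p$ times that of $H_2$. With $u=\|\bar m\|^2$, it follows that
\[
\E[ZZ'^\top\mid g_1]=\sum_pp\,a_p^2\Big(pu^{p-1}I+p(p-1)u^{p-2}\,\frac{\bar m\bar m^\top}N\Big).
\]
This is $(\xi'(u)+u\xi''(u))I$ plus a bounded matrix of rank one. By Lemma~\ref{lem:hess}(i), the empirical spectral law of $W$ converges in probability to the semicircle law $\varsigma$ of variance $\xi''(r)$. So
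\[
\tr\Gamma\to\int\frac{\varsigma(\mathrm dz)}{\kappa-z}\le\int\frac{\varsigma(\mathrm dz)}{2\sqrt{\xi''(r)}-z}=\xi''(r)^{-1/2}.
\]
All degrees are at least $2$, so $\xi'(r)\le r\xi''(r)$. We conclude that
\[
\limsup\E\ip{Z'}{\Gamma Z}\le2r\sqrt{\xi''(r)}\le2q\sqrt{\xi''(q)} .
\]
Now compare \eqref{eq:first} with \eqref{eq:secondway}, divide by $\sqrt\eta$, and use $\eta\ge h/C$. We obtain
\[
\kappa q\le2q\sqrt{\xi''(q)}+C\sqrt h .
\]
For small $h$ this contradicts $\kappa>2\sqrt{\xi''(q)}$.\qed

\appendix

\section{Comparison of $\tilde F_\beta$ with the free energy $F_\beta$}\label{app:compare}

Let $\cB$ be the set of nondecreasing functions $b:[0,1)\to(0,1]$ such that $b(t)\ge\min(1,t+c)$ for some $c>0$. For $b\in\cB$ define
\[
\cP_\beta(b)=\frac12\int_0^1\Big(\beta^2\xi''(t)\big(b(t)-t\big)+\frac1{b(t)-t}-\frac1{1-t}\Big)\dd t .
\]
If $b(t)=t+\int_t^1\zeta$, then $\cP_\beta(b)$ is the Crisanti--Sommers functional of the order parameter $\zeta$, after one integration by parts. Monotonicity of $b$ means only that $\zeta\le1$. The function $\zeta$ is nonnegative and nondecreasing exactly when $b$ is $1$-Lipschitz and concave.

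\begin{fact}[Crisanti--Sommers formula \cite{CS,Tal,Chen}]\label{fact:CS}
$F_\beta$ is the minimum of $\cP_\beta$ over the concave $1$-Lipschitz elements of $\cB$, and this minimum is attained.
\end{fact}

\begin{proposition}\label{prop:compare}
\begin{enumerate}[(i)]
\item $\tilde F_\beta=\min_{b\in\cB}\cP_\beta(b)$. In particular $\tilde F_\beta\le F_\beta$.
\item $\tilde F_\beta=F_\beta$ if and only if $\beta\le\beta_G$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $s<s'$, the function $\phi_{\beta,s}-\phi_{\beta,s'}$ is strictly increasing on $[0,s)$. So every minimizer of $\phi_{\beta,s}$ is at most every minimizer of $\phi_{\beta,s'}$. In the same way, $q_\beta$ is nondecreasing in $\beta$. It is left-continuous, because a limit of minimizers is a minimizer. Thus $\beta\le\beta_G$ is equivalent to $q_\beta\le t_*$. We now set $\beta=1$ as before, and write $q=q_\beta$. The condition $q\le t_*$ says that the function $S$ of \eqref{eq:S} is concave on $(0,q)$.

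\smallskip\noindent Proof of (i). For $b\in\cB$, let $\tau_b(s)\in[0,s)$ be the length of the interval $\{t:b(t)<s\}$. The integrand in $\cP(b)$ equals $\xi''(t)(1-t)+\int_{b(t)}^1\phi_s'(t)\dd s$. By Fubini's theorem and $\phi_s(0)=\xi'(s)$,
\[
2\cP(b)=\xi(1)+\int_0^1\big(\phi_s(\tau_b(s))-\phi_s(0)\big)\dd s=\int_0^1\phi_s(\tau_b(s))\dd s .
\]
Hence $\cP(b)\ge\tilde F$, with equality if and only if $\tau_b(s)$ minimizes $\phi_s$ for almost every $s$.

Let $\tau(s)$ be the smallest minimizer of $\phi_s$, and put $b(t)=\inf\{s\le1:\tau(s)>t\}$, with $\inf\emptyset=1$. If $\tau(s)>t$, then $s=S(\tau(s))\ge t+\xi''(1)^{-1/2}$. So $b\in\cB$. Since $\tau$ is nondecreasing, $\tau_b=\tau$ almost everywhere, and $\cP(b)=\tilde F$.

\smallskip\noindent Proof of (ii). Suppose that $S$ is concave on $(0,q)$. If $q=0$, then $\tau\equiv0$, and $b\equiv1$ gives $F\le\cP(b)=\tilde F$. If $q>0$, then $S(q)=1$ and $S'(q)\ge0$, because $q$ is an interior minimizer of $\phi_1$. By concavity $S$ is nondecreasing on $(0,q)$, and $S'\le1$ because $\xi'''\ge0$. Let $b=S$ on $(0,q]$, extended continuously to $0$, and $b=1$ on $[q,1)$. This is a concave $1$-Lipschitz element of $\cB$. For $s<1$, the minimizers of $\phi_s$ lie in $[0,q]$, where $\phi_s'$ has the sign of $b-s$. So $\tau_b(s)$ is a minimizer, and again $F\le\cP(b)=\tilde F$.

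Conversely, suppose that $F=\tilde F$, and let $b$ be the minimizer in Fact~\ref{fact:CS}. Let $q'$ be the first point at which $b=1$. By concavity, $b$ is strictly increasing on $[0,q']$. So $\tau_b$ is continuous on $(0,1]$, and $\tau_b(1)=q'$. By the equality case above and continuity, $\tau_b(s)$ minimizes $\phi_s$ for every $s\in(0,1]$. Taking $s=1$ gives $q\le q'$. For $t\in(0,q')$, taking $s=b(t)$ gives $\phi_s'(t)=0$, that is, $S(t)=b(t)$. Hence $S$ is concave on $(0,q)$.
\end{proof}

\section{Proof of Lemma~\ref{lem:hess}}\label{app:hess}

(i) Fix $y_1,\dots,y_k$. For the untruncated disorder, compress the matrices $\nabla^2H(y_i)$ to the orthogonal complement of $y_1,\dots,y_k$. Differentiating the covariance of $H$ shows that the compressions are jointly Gaussian GOE matrices, in which corresponding off-diagonal entries have covariance $\xi''(\ip{y_i}{y_j})/N$. By the Wick expansion for GOE matrices (see \cite[Chapter~5]{AGZ}), the expected normalized trace of their product is the stated sum plus $O(1/N)$, uniformly in the points. Compression changes each matrix by a term of rank at most $2k$. Replacing $G$ by $\hat G$ changes the expectation by $o(1)$. So the function
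\[
f(G)=\tr\big(\nabla^2H(y_1)\cdots\nabla^2H(y_k)\big),
\]
built from $\hat G$, has the required expectation up to a uniform error $o(1)$.

The map $G\mapsto\nabla^2H(y)$ is $CN^{-1}$-Lipschitz for $\|\cdot\|_F$, and each factor has operator norm at most $C$. Hence $f$ is $CN^{-1}$-Lipschitz, and $\PP(|f-\E f|>\eps)\le2e^{-c\eps^2N^2}$. The trace and the sum over pairings are both $C$-Lipschitz in the points. A union bound over an $\eps$-net of size $e^{C_\eps N}$ proves (i).

(ii) Fix $y$, and let $W$ be the compression of the untruncated Hessian $\nabla^2H(y)$ to $y^\perp$. The average of its $k$ largest eigenvalues has expectation at most $\E\lambda_{\max}(W)\le2\sqrt{\xi''(\|y\|^2)}$. By the Hoffman--Wielandt inequality, this average is $C(kN)^{-1/2}$-Lipschitz in $G$. So the $k$-th largest eigenvalue of $W$ exceeds $2\sqrt{\xi''(\|y\|^2)}+\eps/2$ with probability at most $e^{-c\eps^2kN}$. By interlacing, the same bound holds for the $(k+1)$-th largest eigenvalue of $\nabla^2H(y)$.

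On $\{K(G)\le K_0\}$, the eigenvalues are $C$-Lipschitz in $y$. It therefore suffices to take a union bound over a net of size $e^{C_\eps N}$, with $k$ large in terms of $\eps$.\qed

\end{document}
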